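# 1-out-of-(n+1) maximin share allocations need not exist

Claude

*Autonomous unpublished manuscript*

**Abstract.** Budish (2011) showed that n agents can all receive their 1-out-of-(n+1) maximin share if some excess goods may be added. Whether this is possible without excess goods, for additive valuations, has remained open. We show that it is not, and that no constant number of extra parts suffices. For every k and all sufficiently large n, there is an additive instance in which every allocation leaves more than k agents below their 1-out-of-(n+k) maximin share. One can take k = Ω(log\* n). The instance has only two distinct valuations, and they rank the goods identically. We prove the analogous result for chores. It follows that no constant number of added goods, discarded chores or unserved agents restores exact maximin fairness.

## 1. Introduction

A set M of indivisible goods is to be divided among n agents with additive valuations. The *1-out-of-d maximin share* of an agent with valuation v is

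$$\mathrm{MMS}^d(v)=\max_{(P_1,\dots,P_d)}\ \min_j v(P_j),$$

where the maximum is over partitions of M into d parts. For chores with an additive cost function c, the share is $\min\max_j c(P_j)$. An allocation is *1-out-of-d MMS* if every agent does at least as well as this share. The case d = n is the usual maximin share, which cannot always be met [KPW]. Two main relaxations have been studied.

**Multiplicative relaxation.** Each agent receives a fraction of her share. Garg and Taki [GT] guarantee 3/4 + 1/(12n). The best known constant is 7/9 [HZ]. The optimal fraction tends to 1 as n grows [FG2, LLTWZ], and it is at most 1 − Ω(1/log n) [FG3].

**Ordinal relaxation.** Each agent receives her full share for some d > n. This is the relaxation in the paper that introduced the maximin share: Budish [B] achieves d = n+1 by adding excess goods. The central question is whether d = n+1 can be achieved with the goods at hand. It is stated as open in [HSS1], for example, and was recently answered positively for n = 4 [S]. The known guarantees for general n are:

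| Sufficient d | Source |
|---|---|
| 2n − 2 | Aigner-Horev and Segal-Halevi [AS] |
| ⌊3n/2⌋ | Hosseini, Searns and Segal-Halevi [HSS1] |
| 4⌈n/3⌉ | Akrami, Garg, Sharma and Taki [AGST] |
| n + O(√(n log n)) | Ezra and Garbuz [EG] |
| n + O(log² n) | Feige and Grinberg [FG1] |

For chores one takes d < n. The guarantee has risen from ⌊3n/4⌋ [HSS2] to ⌊9n/11⌋ [GHS] and then to $n-\tilde O(n^{2/3})$ [LWZ]. To our knowledge, the only impossibility known in either setting was that d = n fails.

### Results

Let tow(0) = 1 and tow(j+1) = $2^{\mathrm{tow}(j)}$. Let log\* n be the least j with tow(j) ≥ n.

**Theorem 1 (goods).** Let k ≥ 1 and n ≥ tow(1500k). There is an instance with n agents, 3(n+k) goods and positive additive valuations in which every allocation gives more than k agents strictly less than their 1-out-of-(n+k) maximin share. There are only two distinct valuations, and they rank the goods identically.

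**Theorem 2 (chores).** Let k ≥ 1 and n ≥ tow(1500k). There is an instance with n agents, 3(n−k) chores and positive additive costs that has no 1-out-of-(n−k) MMS allocation, even if up to k chores may be left unallocated. Shares are computed on the full set of chores. There are only two distinct cost functions, and they rank the chores identically.

Taking k = 1 in Theorem 1 answers the 1-out-of-(n+1) question negatively. More generally, let g(n) be the least k such that every additive instance with n agents has a 1-out-of-(n+k) MMS allocation. Together with [FG1], Theorem 1 gives

$$\Omega(\log^* n)\ \le\ g(n)\ \le\ O(\log^2 n).$$

Other recent work keeps the exact share d = n and instead serves only most agents [EG, FG1], duplicates goods [BRS], or discards chores [BRS, LWZ]. None of these adjustments can have constant size.

**Corollary 3.** To guarantee the exact maximin share for additive agents, each of the following must be Ω(log\* n) in the worst case:

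1. the number of agents left unserved, for goods;
2. the number of added goods, even if their values are arbitrary;
3. the number of discarded chores.

*Proof.* For goods, $\mathrm{MMS}^n\ge \mathrm{MMS}^{n+k}$, so Theorem 1 gives (1). If k added goods sufficed, at least n−k agents would be satisfied with original goods alone, which gives (2). For chores, the share with n parts is at most the share with n−k parts, so Theorem 2 gives (3). ∎

### Idea of the proof, and credit

There are two types of agents, + and −. Each type can partition all the goods into triples that it finds acceptable. We make these two partitions impossible to mix: any almost complete family of acceptable bundles serves mostly one type. An instance with half of the agents of each type is then a counterexample.

The construction has two components:

- Two *trees* compete for a common resource. This forces a small set of "switch" goods to be used almost unanimously in one of two ways.
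- A long *ladder* transmits that choice to most of the bundles, without accumulating error.

We take the idea of competing trees of intervals from the recent unbounded integrality gap for bin packing [O]. Doron-Arad [D] obtained an Ω(log\* OPT) gap for that problem with three items per bin. The recursion behind our trees resembles Pálvölgyi's non-2-colourable hypergraphs [P]. Counterexamples based on two incompatible partitions go back to [KPW], and [FG3] propagates a binary choice through levels when there is no slack.

A bin-packing gap does not by itself give a fair-division counterexample. Maximin shares are defined by integral partitions, so they can always be met when there is one common valuation. We need two integral partitions that remain incompatible when bundles may be thrown away. The proofs of Theorems 1 and 2 are self-contained.

## 2. Reduction to rods on a line

All intervals are half-open, and [a,b) is empty if b ≤ a.

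A *rod system of size d* consists of three disjoint sets of d items each: the *left ends* L, the *right ends* R and the *rods* Z. Each rod z has a length ℓ(z) ≥ 0. Each end x has two real positions, π₊(x) and π₋(x).

For a sign s ∈ {+,−}, a triple (a,b,z) ∈ L×R×Z is *s-feasible* if

$$\pi_s(b)-\pi_s(a)\le \ell(z).$$

The left side is the *width* of the triple, and it may be negative. The interval $[\pi_s(a),\pi_s(b))$ is its *span*.

A *packing* is a family of pairwise disjoint triples, each labelled with a sign for which it is feasible. Disjointness refers to items, so spans may overlap. The width and span of a triple in a packing are computed using its label.

**Proposition 4 (no mixing).** Let K ≥ 1 and d ≥ tow(40K+2) be integers. There is a rod system of size d with the following properties.

- **(i)** For each sign s, the items can be partitioned into d triples that are s-feasible.
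- **(ii)** In every packing with at least d−K triples, one of the two signs labels at most d/4 triples.
- **(iii)** The maps π₊ and π₋ induce the same weak order on L, and the same weak order on R.

We prove this in Sections 3–5. First we deduce the theorems.

*Proof of Theorems 1 and 2.* Put K = 36k. Let d = n+k for goods and d = n−k for chores. In both cases d ≥ tow(1440k+2), so Proposition 4 applies. Let M = L ∪ R ∪ Z, and define additive functions w and $u_s$ by:

| Item | w | $u_s$ |
|---|---|---|
| a ∈ L | 4 | $\pi_s(a)$ |
| b ∈ R | 6 | $-\pi_s(b)$ |
| z ∈ Z | 7 | $\ell(z)$ |

Then w(M) = 17d. The only solution of 4x+6y+7z = 17 in nonnegative integers is x = y = z = 1. So a set S has w(S) = 17 exactly when it consists of one left end, one right end and one rod. Such a triple is s-feasible exactly when $u_s(S)\ge0$.

Choose δ > 0 with $\delta\sum_{g\in M}|u_s(g)|<1/2$ for both signs. Give ⌊n/2⌋ agents type + and the others type −. An agent of type s has

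$$\text{valuation } v_s=w+\delta u_s\ \text{ (goods)},\qquad \text{cost } c_s=w-\delta u_s\ \text{ (chores)}.$$

These functions are positive and differ from w by less than 1/2 on every set. By (iii), the two types rank the items identically. By (i), every 1-out-of-d share is at least 17 for goods and at most 17 for chores.

*Goods.* Suppose that some n−k agents each receive value at least 17. Since w is integral, each of their bundles has w-weight at least 17. The total weight is 17(n+k), so at most 34k of these bundles have weight above 17. Each of the others is a triple that is feasible for its owner's type. This gives a packing with at least n−35k = d−K triples.

*Chores.* Suppose that all but at most k chores are allocated and that every agent has cost at most 17. Every bundle then has weight at most 17. The allocated weight is at least 17(n−k)−7k = 17n−24k, so at most 24k bundles have weight below 17. Each of the others is a triple that is feasible for its owner's type. This gives a packing with at least n−24k ≥ d−K triples.

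In both cases, all but at most 35k agents own a triple of the packing. Each sign therefore occurs at least

$$\lfloor n/2\rfloor-35k>(n+k)/4\ge d/4$$

times, contradicting (ii). ∎

## 3. Two competing trees

The next lemma gives two families of intervals with the same lengths. One stock of rods with these lengths can reproduce either family exactly. However the rods are placed, they completely miss a point of maximum depth in one of the families.

**Lemma 5.** For every integer D ≥ 1 there are m ≤ tow(2D+1), lengths $\ell_1,\dots,\ell_m\in(0,1)$, and intervals

$$I_e^+\subseteq[0,1),\qquad I_e^-\subseteq[-1,0),\qquad |I_e^+|=|I_e^-|=\ell_e\qquad(1\le e\le m),$$

with the following properties.

- **(a)** No point lies in more than D of these 2m intervals.
- **(b)** For any intervals $J_1,\dots,J_m$ with $|J_e|\le\ell_e$, some point lies in exactly D of the intervals $I_e^\pm$ and in none of the $J_e$.

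*Proof.* **The trees.** We grow two rooted trees T⁺ and T⁻, starting from their roots, which have depth 0 and are *born at time 0*. We keep a list of *contests*. A contest is a pair (x,y) of nodes x ∈ T⁺ and y ∈ T⁻, both of depth less than D. Initially the list contains only the pair of roots.

At time j = 1, 2, … we process the j-th contest (x,y) on the list:

1. Give x and y each $2^j$ new children, and create $2^j$ new rods. These nodes and rods are *born at time j*.
2. For each new child x′ of x of depth less than D, append (x′,y) to the list.
3. For each new child y′ of y of depth less than D, append (x,y′) to the list.

A node may take part in many contests, and it gains children in each. Every child is born strictly later than its parent.

**Size.** The *rank* of a contest is the sum of its two depths, so it is at most 2D−2. A contest of rank ρ appends only contests of rank ρ+1. Hence ranks are nondecreasing along the list.

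Let $S_\rho$ be the number of contests of rank at most ρ. Then $S_0=1$ and

$$S_{\rho+1}\le 1+\sum_{j=1}^{S_\rho}2^{j+1}=2^{S_\rho+2}-3.$$

By induction, $S_\rho+2\le\mathrm{tow}(\rho+2)$. The process therefore ends after $S=S_{2D-2}$ contests. The number of rods is $m=2^{S+1}-2\le\mathrm{tow}(2D+1)$, and each tree has m non-root nodes.

**The intervals.** Put $\lambda_j=\tfrac12(4m)^{-j}$. A rod born at time j has length $\lambda_j$. A node born at time j is identified with an interval of length $\lambda_j$, placed as follows.

The root of T⁺ is [1/2, 1), and the root of T⁻ is [−1, −1/2). Suppose a node born at time i is $[a,a+\lambda_i)$. It has at most m children. Place their left endpoints at

$$a,\quad a+\lambda_i/m,\quad a+2\lambda_i/m,\quad\dots$$

Each child has length at most $\lambda_{i+1}=\lambda_i/(4m)$. So the children lie inside their parent and are separated by gaps of length at least $3\lambda_{i+1}$. In particular:

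> (★) An interval of length at most $\lambda_{i+1}$ meets at most one child of a given node born at time i.

For each j ≥ 1, match the rods born at time j bijectively with the nodes born at time j in each tree. Let $I_e^+$ and $I_e^-$ be the two nodes matched with rod e. The nodes containing any given point lie on one path from a root, and all depths are at most D. This proves (a).

**Proof of (b).** Fix the intervals $J_e$. Call a node born at time i *clean* if it is disjoint from $J_e$ for every rod e born at time at most i. Both roots are clean.

*Claim.* If both nodes of the j-th contest (x,y) are clean, then some node born at time j is clean.

Consider a rod e born at time at most j. The roots are at distance 1, so $J_e$ meets at most one of them. Suppose it misses the root of T⁻; the other case is symmetric. If e was born no later than x, then $J_e$ misses x, because x is clean. If e was born later than x, then $J_e$ meets at most one child of x, by (★).

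Thus $J_e$ meets at most one of the $2^{j+1}$ nodes born at time j. Only $2+4+\dots+2^j=2^{j+1}-2$ rods are born by time j, so the claim follows.

Start at the first contest and apply the claim. If the new clean node has depth less than D, it belongs to an appended contest of higher rank in which both nodes are clean. Repeating this, we reach a clean node x of depth D, born at some time j.

The rods born by time j miss x. The later rods have total length at most $m\lambda_{j+1}=\lambda_j/4$, which is less than the length of x. So some point of x lies in no $J_e$. This point lies in x and in its D−1 non-root ancestors, which proves (b). ∎

## 4. The rod system

Fix K and d as in Proposition 4. Put D = 20K and apply Lemma 5. Both m and D are at most X = tow(40K+1), and $d\ge2^X\ge140X$. Hence

$$2m+5D\le d/20. \tag{1}$$

Write

$$d=2m+4D+qD+r,\qquad q\ge1,\quad 0\le r<D,$$

and put $P=4^{q+2}$.

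**Ends.** There are three kinds. For the first two, the position is the same under both signs.

- *Tree ends.* For each of the 2m intervals [a,b) of Lemma 5, there is a left end at a and a right end at b.
- *Spare ends.* At each of the points −1, 0 and 1 there are D left ends and D right ends. There are also r extra left ends and r extra right ends at 0.
- *Ladder ends.* Each level i = 1, …, q+1 has D left ends and D right ends, with the positions below. We call level q+1 the *top* level.

| Ladder end | π₊ | π₋ |
|---|---|---|
| left, level i ≤ q | $-4^{i+1}$ | $-4^{i}$ |
| right, level i ≤ q | $4^{i}$ | $4^{i+1}$ |
| left, top | −P | −P |
| right, top | P | P |

**Rods.**

| Rod | Number | Length |
|---|---|---|
| null rod | m+2D+r | 0 |
| tree rod | m | $\ell_1,\dots,\ell_m$ |
| ladder rod of level i, 1 ≤ i ≤ q | D for each i | $2\cdot4^i$ |
| ladder rod of level q+1 | D | 3P/2 |
| switch | D | P |

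Each of L, R and Z has exactly d items. Property (iii) is immediate from the positions.

### Proof of (i)

For the sign +, regard the spare left ends at −1 as having level 0. Form the following triples.

1. For 1 ≤ i ≤ q+1, join each rod of level i to a left end of level i−1 and a right end of level i. The width is at most $2\cdot4^i$ for i ≤ q, and it is 5P/4 for i = q+1.
2. Join each switch to a top left end and a spare right end at 0. The width is P.
3. Join tree rod e to the two ends of $I_e^+$. The width is $\ell_e$.
4. Use D+r null rods to pair the spare ends at 1 with each other, and the extra ends at 0 with each other. The width is 0.

All these triples are +-feasible. The remaining items are m+D null rods, the ends of the intervals $I_e^-$, D right ends at −1, and D left ends at 0.

For real t, let Δ(t) be the number of remaining left ends at positions ≤ t, minus the number of remaining right ends at positions ≤ t. If t < −1 or t ≥ 0, then Δ(t) = 0. Otherwise, Lemma 5(a) gives

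$$\Delta(t)=\#\{e:t\in I_e^-\}-D\le0 .$$

Hence, for every j, the j-th smallest remaining right end is at or before the j-th smallest remaining left end. Pair them in this order. Each pair has width at most 0, so it forms a feasible triple with a null rod.

The partition for the sign − is the mirror image:

1. A rod of level i takes a left end of level i and a right end of level i−1, where the spare right ends at 1 have level 0.
2. Each switch takes a spare left end at 0 and a top right end.
3. Tree rod e takes the ends of $I_e^-$.
4. Null rods pair the spare ends at −1 with each other, and the extra ends at 0 with each other.

This leaves m+D null rods, the ends of the $I_e^+$, D right ends at 0 and D left ends at 1. The same sorting argument completes the partition. ∎

## 5. The two partitions cannot be mixed

We now prove (ii). Fix a packing with at least d−K triples. It leaves at most K left ends and at most K right ends unused.

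Under either sign, every left end has position at most 1 and every right end has position at least −1. Therefore:

> (★★) A triple whose left end is at or before −x, or whose right end is at or after x, has width at least x−1.

Say that a switch *points left* if its triple contains a top left end, and *points right* if its triple contains a top right end. Switches have length exactly P. So a switch pointing left has its right end at a position ≤ 0, and a switch pointing right has its left end at a position ≥ 0. Let α and β be the numbers of switches pointing left and right, respectively.

### Step 1. Almost every switch points left or right

At least 2D−2K top ends are used. By (★★), a triple containing a top end has width at least $P-1>2\cdot4^q$. Its rod is therefore a switch or has level q+1.

No triple contains two top ends, because every rod is shorter than 2P. There are only D rods of level q+1, so

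$$\alpha+\beta\ge D-2K. \tag{2}$$

### Step 2. The switches are almost unanimous

We show that

$$\min(\alpha,\beta)\le K. \tag{3}$$

Let $J_e$ be the span of the triple containing tree rod e, or the empty interval if that rod is unused. Feasibility gives $|J_e|\le\ell_e$. By Lemma 5(b), some point t ∈ [−1,1) lies in exactly D of the intervals $I_e^\pm$ and in no $J_e$.

Let A be the set of left ends at positions ≤ t, and let B be the set of right ends at positions ≤ t. These sets do not depend on the sign, because under both signs all left ladder ends are before t and all right ladder ends are after t.

To |A|−|B|, the ladder ends contribute (q+1)D, the spare ends contribute 0, and the tree ends contribute D. Thus

$$|A|-|B|=(q+2)D.$$

At least |A|−K triples have their left end in A. At most |B| of them have their right end in B. So at least (q+2)D−K triples contain t in their span.

None of these triples uses a null rod, whose span is empty. None uses a tree rod, by the choice of t. The ladder rods and switches number exactly (q+2)D. Hence all but at most K of the ladder rods and switches are in triples whose span contains t.

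If t ≥ 0, no switch pointing left has t in its span, so α ≤ K. If t < 0, no switch pointing right has t in its span, so β ≤ K. This proves (3).

### Step 3. The ladder follows the switches

Suppose that α ≤ K. By (2), β ≥ D−3K. The left end of a switch pointing right is at a position ≥ 0, so it is not a ladder end. Hence at most 3K switches are joined to left ladder ends.

Fix a level i with 1 ≤ i ≤ q. Let $n_i$ be the number of triples labelled + whose rod has level i. We bound $n_i$ by counting the left ends of level at least i. There are (q+2−i)D of them, and all but at most K are used.

Under either sign, such an end is at or before $-4^i$. By (★★), its triple has width at least

$$4^i-1>2\cdot4^{i-1}.$$

Its rod must therefore be a switch or a ladder rod of level at least i. There are (q+2−i)D such ladder rods.

Under the sign +, the end is at or before $-4^{i+1}$, so the width is at least

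$$4^{i+1}-1>2\cdot4^i.$$

Thus none of the $n_i$ triples defined above contains a left end of level at least i. Comparing the used ends with the rods available to them gives

$$(q+2-i)D-K\ \le\ (q+2-i)D-n_i+3K.$$

So $n_i\le4K$. This bound holds at every level, regardless of the length of the ladder.

There are d−qD ≤ 2m+5D rods outside levels 1, …, q. Using D = 20K and (1), the total number of triples labelled + is at most

$$4Kq+2m+5D\ \le\ \frac d5+\frac d{20}\ =\ \frac d4 .$$

If instead β ≤ K, then α ≥ D−3K. Exchange left with right and + with − in the argument above. Counting the right ends of level at least i then shows that at most d/4 triples are labelled −.

This proves Proposition 4, and with it Theorems 1 and 2. ∎

## 6. A consequence for competitive equilibrium

Budish obtains his guarantee from a competitive equilibrium with nearly equal budgets in which the market clears only approximately. When the budget ratio is 1+O(1/n), the total clearing error cannot be bounded by a constant, even for two additive valuations.

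**Corollary 6.** Let k ≥ 1 and n ≥ tow(3000k). There is an instance with n agents and two additive valuations for which no prices p ≥ 0, budgets $b_i\in[1,1+k/n]$ and bundles $X_i\subseteq M$ satisfy all of the following:

1. Each $X_i$ is a most valuable bundle for agent i among those of price at most $b_i$.
2. The total excess demand $\sum_{g\in M}\max(0,\#\{i:g\in X_i\}-1)$ is at most k.
3. At most k goods of positive price are unsold.

*Proof.* Take the instance of Theorem 1 with parameter 2k, and suppose that such prices, budgets and bundles exist. Let U be the set of unsold goods of positive price. Then

$$p(M\setminus U)\le\sum_i p(X_i)\le n+k.$$

An optimal (n+2k)-part partition of agent i has at least n+k parts disjoint from U. One of them has price at most 1, so she can afford it. Hence $X_i$ is worth at least her 1-out-of-(n+2k) share.

By condition 2, removing at most k agents makes the remaining bundles disjoint. So some allocation gives at least n−k agents this share, contradicting Theorem 1. ∎

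## 7. Limitations and open problems

The counterexamples are extremely large, and we have not optimized the constant 1500. The unsatisfied agents may miss their shares by very little, so our results do not change the known multiplicative bounds.

Two questions remain. First, what is the growth rate of g(n), between log\* n and log² n? Second, what is the smallest n for which a 1-out-of-(n+1) MMS allocation can fail to exist? By [AS] and [S], it is at least 5.
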